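\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lm}{\Lambda}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\Iw}{\mathrm{Iw}}
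\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\title{\sc The Main Conjecture of Noncommutative Iwasawa Theory for CM Extensions of Totally Real Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and $F$ a totally real number field. Under the hypothesis $\mu=0$, the noncommutative Main Conjecture is known for totally real $p$-adic Lie extensions of $F$. We prove it, under the same hypothesis, for CM extensions, where the Iwasawa module is no longer torsion. The zeta element interpolates critical values of Artin $L$-functions on both sides of the functional equation. There is no condition on the Galois group or on the ramification at $p$. The new ingredient is an unconditional local theorem, which is a form of Kato's local $\ve$-conjecture for Artin motives with noncommutative coefficients.
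\end{abstract}

\tableofcontents

\section{Introduction}

The Main Conjecture for a totally real $p$-adic Lie extension relates a torsion Iwasawa module to the values of Artin $L$-functions at negative integers. Once $\mu_p$ is adjoined, the Iwasawa module acquires a second half. This half is not torsion, and it should be related to the critical values at positive integers. Our purpose is to prove the Main Conjecture for the two halves together.

\subsection{Iwasawa theory for CM extensions}

Throughout, $p$ is odd and $F$ is totally real of degree $d$. We fix embeddings of $\bar\mQ$ in $\mC$ and $\bar\mQ_p$, and a compatible system $(\zeta_\nu)$ of primitive $p^\nu$th roots of unity. We write $\kappa$ for the cyclotomic character.

\begin{definition}
A Galois extension $F_\infty/F$ is CM-admissible if $G=\Gal(F_\infty/F)$ is a $p$-adic Lie group, $F_\infty/F$ is unramified at the finite primes outside a finite set $\Sigma$, and $F_\infty$ is a CM field containing $\mu_{p^\infty}$.
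\end{definition}

The maximal totally real subfield $F_\infty^+$ is then admissible in the sense of Kakde \cite{Ka1}, and every admissible extension becomes CM-admissible on adjoining $\mu_p$. The \emph{hypothesis $\mu=0$} says that the Galois group of the maximal abelian pro-$p$ extension of $F_\infty^+$ unramified outside $\Sigma$ is finitely generated over the Iwasawa algebra of $\Gal(F_\infty^+/F^{cyc})$.

Let $\lm=\lm(G)$ be the Iwasawa algebra and $S$ its canonical Ore set \cite{CFKSV}. We use right modules, so that $\partial:K_1(\lm_S)\to K_0(\lm,\lm_S)$ sends $a\in S$ to $[\lm/a\lm]$. This map is surjective \cite[\S1.1]{Ka1}. An element $\xi\in K_1(\lm_S)$ has a value $\xi(V)\in\bar\mQ_p\cup\{\infty\}$ at each continuous representation $V$ of $G$. Put
\[
\cC=R\G(G_{F,\Sigma},\lm),\qquad T=\Ind_F^{\mQ}\lm ,
\]
where the Galois group acts on $\lm$ by left multiplication. The complex $\cC$ is the $\lm$-dual of the complex $C(F_\infty/F)$ defined as in \cite{Ka1}, whose cohomology groups are $\mZ_p$ and the $\Sigma$-ramified Iwasawa module of $F_\infty$. By Shapiro's lemma $R\G(\mQ_p,T)=\bigoplus_{v|p}R\G(F_v,\lm)$.

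Complex conjugation $j$ is central in $G$, and gives $\lm=\lm^+\times\lm^-$. The usual Main Conjecture concerns $\cC^+$. Since $H^1(\cC^-)$ has rank $d$ over $\lm^-$, we must divide by a free module before taking a characteristic element.

\begin{definition}
A frame is a $\lm$-linear map $u:T^-\to H^1(\cC)$ such that the cone $\cC_u$ of $T^-[-1]\to\cC$ is $S$-torsion. A local frame is a $\lm$-linear map $u:T\to H^1(\mQ_p,T)$ such that the cone $\cC_{p,u}$ of $T[-1]\to R\G(\mQ_p,T)$ is $S$-torsion.
\end{definition}

We need three local quantities. Let $W$ be an Artin representation of $G_{\mQ_p}$ over a finite extension $E\subset\bar\mQ_p$ of $\mQ_p$, with ring of integers $\cO$.

\emph{The local constant.} Let $a(W)$ be the exponent of the conductor. Let $\ve(W)$ be Deligne's constant \cite{De} for the additive character $p^{-\nu}\mapsto\zeta_\nu^{-1}$ and the measure giving $\mZ_p$ volume $1$. Uniformisers correspond to the geometric Frobenius $\Fr$. Thus $\ve(\chi\circ\kappa)=\sum_a\chi(a)^{-1}\zeta_\nu^{-a}$ for a character $\chi$ of $\mZ_p^\times$ of conductor $p^\nu>1$.

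\emph{The unramified period.} Fix a lift $\tilde\vp\in G_{\mQ_p}$ of the arithmetic Frobenius $\sigma$ with $\kappa(\tilde\vp)=1$. Fix trace compatible normal integral basis generators $b_f$ of the unramified extensions of $\mQ_p$ of degree $f$. Put $\Omega(W)=\det\bigl(\sum_{l \bmod f}\sigma^l(b_f)\tilde\vp^{\,l}\mid W\bigr)$ for $f$ sufficiently divisible. This is a unit of $\hat\mZ_p^{nr}\otimes\cO$, and $\sigma\Omega(W)=\det(\tilde\vp|W)^{-1}\Omega(W)$. Passing to the limit defines $\Omega$ for every continuous representation. We use the same symbol for its image in $\mC_p$.

\emph{The regulator.} Let $\rho$ be an Artin representation of $G$, let $W=\Ind_F^\mQ\rho$, and let $i\geq0$. Let $u$ be a local frame, or a frame if $\rho\kappa^{-i}$ is odd. Then $\Reg_u(\rho\kappa^{-i})$ is the determinant of
\[
W=W(-i)\xrightarrow{u}H^1(\mQ_p,W(-i))\xrightarrow{\exp^*}D_{\dR}(W(-i))=(\bar\mQ_p\otimes_{\mQ_p}W)^{G_{\mQ_p}}\longrightarrow\bar\mQ_p\otimes_EW .
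\]
Here $(\zeta_\nu)$ identifies the vector spaces $W$ and $W(-i)$.

\subsection{The known cases}

Following a strategy of Burns and Kato, Kakde \cite{Ka1} proved the Main Conjecture, assuming $\mu=0$, for totally real extensions with Galois group $H\rtimes\mZ_p$ of special type, where $H$ is abelian and pro-$p$. The condition on the group was removed by Ritter and Weiss \cite{RW} in dimension one and by Kakde \cite{Ka2} in general. Johnston and Nickel \cite{JN} dispensed with $\mu=0$ for one dimensional groups with abelian Sylow $p$-subgroup. These theorems all concern $\cC^+$.

The statement for $\cC^-$ belongs to the conjectures of Kato \cite{Kato} and Fukaya--Kato \cite{FK}. The passage from $\cC^+$ to $\cC^-$ requires their local $\ve$-conjecture for $T$. That conjecture is known for crystalline and trianguline representations \cite{BB,LVZ,N2} and in rank two \cite{N3,RJ2}. These results cover $T$ when the completions of $F_\infty$ above $p$ are abelian over $\mQ_p$. At finite level, Breuning's form of it is known for tame extensions \cite{Br} and for certain weakly ramified ones \cite{BlC}. For abelian extensions of totally real fields, Sakamoto \cite{Sa} builds higher rank Euler systems from $p$-adic $L$-functions after choosing a basis of the local cohomology, and Atsuta \cite{At} studies zeta elements and the functional equation. We know of no earlier result that allows arbitrary ramification at $p$, even for abelian $G$.

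\subsection{The strategy}

For a ramified $W$ one has a Coleman map only near the boundary of weight space. In section 3 we write it as a differential operator of infinite order. It is the push-forward by the logarithm in the sense of Colmez \cite{Cz}; compare the boundary $L$-functions of Rodrigues Jacinto \cite{RJ1}. Nakamura \cite{N3} proposed that the $\ve$-isomorphism is a determinant of this kind, the difficulty being to extend it to all of weight space. In section 4 we do so by a Liouville argument in the unramified twist. A theorem of Chinburg, Pappas and Taylor then gives the congruences required for an element of $K_1$.

At that stage the interpolation formula is known only for very ramified twists. In section 5 we join an arbitrary character of a local field to such a twist, along the character variety of Schneider and Teitelbaum. Two of the steps there have precedents. The comparison of a de Rham representation with its differential equation is due to Nakamura \cite{N1} and Ishida--Nakamura \cite{IN}. Lubin--Tate $\ve$-isomorphisms for analytic cohomology are constructed in \cite{MSVW}.

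\subsection{Results proven in this paper}

Artin $L$-functions are formed with arithmetic Frobenius elements, and $q_v$ is the norm of $v$.

\begin{theorem}\label{main}
Let $F_\infty/F$ be CM-admissible and satisfy the hypothesis $\mu=0$. Then frames exist. For each frame $u$ there is $\zeta_u\in K_1(\lm_S)$ with $\partial\zeta_u=[\cC_u]$ which has the following values, for every Artin representation $\rho$ of $G$.

(a) If $k\geq2$ and $\rho(j)=(-1)^k$, then $\zeta_u(\rho\kappa^k)=L_\Sigma(\rho,1-k)$.

(b) If $i\geq1$ and $\rho(j)=(-1)^{i+1}$, then, with $W=\Ind_F^\mQ\rho$ and $n=\dim W$,
\[
\zeta_u(\rho\kappa^{-i})=\frac{\Omega(W)}{\Reg_u(\rho\kappa^{-i})}\cdot\frac{L(\rho^\vee,-i)}{i!^{\,n}\,p^{ia(W)}\ve(W)}\cdot\prod_{v\in\Sigma}P_v .
\]
Here $P_v=\det(1-q_v^{-i-1}\Fr_v^{-1}|\rho^{I_v})$ for $v|p$ and $P_v=\det(1-q_v^{i+1}\Fr_v|\rho^{I_v})$ for $v\nmid p$. The value is $\infty$ if the regulator vanishes.

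The element $\zeta_u$ is unique up to the image of $SK_1(\lm)$, the group of elements of $K_1(\lm)$ with value $1$ at all Artin representations.
\end{theorem}

The plus part of this statement is the theorem of \cite{Ka2}, which we use. The minus part is new. By the functional equation, the last two factors in (b) together equal $2^n(2\pi\sqrt{-1})^{-n(i+1)}L_\Sigma(\rho,1+i)$ times local constants at the places other than $p$. So in both (a) and (b) the value at $\rho\kappa^k$ is $L_\Sigma(\rho,1-k)$, suitably normalised.

The local theorem behind this needs no hypothesis on $\mu$.

\begin{theorem}\label{local}
Let $F_\infty/F$ be CM-admissible. For every local frame $u$ there is $\xi_u\in K_1(\lm_S)$ with $\partial\xi_u=-[\cC_{p,u}]$ and
\[
\xi_u(\rho\kappa^{-i})=i!^{\,n}\,p^{ia(W)}\ve(W)\,\frac{\det(1-p^i\Fr|W^{I_p})}{\det(1-p^{-i-1}\Fr^{-1}|W^{I_p})}\cdot\frac{\Reg_u(\rho\kappa^{-i})}{\Omega(W)}
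\]
for all Artin representations $\rho$ of $G$ and all $i\geq0$ with $H^0(\mQ_p,W(-i))=0$.
\end{theorem}

Theorem \ref{main} has two limitations, both inherited from the totally real case: it assumes $\mu=0$, and it omits the $L$-values at $0$ and $1$. Remark \ref{limits} says what we obtain beyond them.

\section{Local Preliminaries}

\subsection{$(\vp,\G)$-modules}

From now on $\G=\mZ_p^\times$ and $\G_m=1+p^m\mZ_p$. Let $A$ be the $p$-adic completion of $\mZ_p((\pi))$, let $A^\dagger$ be its overconvergent subring, and let $\cR\supset\cR^+$ be the Robba ring and the ring of functions on the open disc. We write $v_r$ for the Gauss valuation with $v_r(p)=1$ and $v_r(\pi)=r$. These rings carry the usual operators $\vp$, $\psi$ and $\g_a$ for $a\in\G$. Put $t=\log(1+\pi)$ and $\nabla=\log\g_a/\log a$. In sections 2--5, when applied to functions, $\partial$ means $(1+\pi)\,d/d\pi$.

The corresponding rings on weight space are $\lm(\G)\subset A(\G)$ and $\cH\subset\cR(\G)$. We extend their coefficients without changing the notation, and put $\lm_E=E\otimes\lm(\G)$. Recall that $\cH^\times=\lm_E^\times$.

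For $L/\mQ_p$ finite and Galois, the field of norms of $L(\mu_{p^\infty})$ gives finite \'etale extensions $B$, $B^\dagger$, $\cR_B$ of $A$, $A^\dagger$, $\cR$. On any given element of $\cR_B$, the ring homomorphism $\iota_\nu=(\vp^{-\nu}\bmod t)$ is defined for $\nu$ large. It takes values in $\bar\mQ_p$, is Galois equivariant, and sends $\pi$ to $\zeta_\nu-1$.

For a lattice $T$ put $R\G_\Iw(T)=R\G(\mQ_p,T\otimes\lm(\G))$. Given a basis $w$ of $\det T$, the element $\oo_T=\Omega(T)w$ is a basis of $\det D(T)$. Determinants of vectors are taken with respect to $w$. For an Artin representation $W$, trivial on $G_L$, put
\[
N(W)=D_\rig(W)=(\cR_B\otimes W)^{\ker\kappa}.
\]
This module is stable under $\partial$. For $x\in N(W)^{\psi=s}$ the element
\[
\ev_s(x)=(ps)^{-\nu}\sum_{a\in\G/\G_\nu}\iota_\nu(\g_ax)\in D_\dR(W)
\]
is independent of large $\nu$. We use the following published results.

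\medskip
\noindent(A) The complex $R\G_\Iw(T)$ is $[D(T)\xrightarrow{\psi-1}D(T)]$ in degrees $1,2$, with $[a]\in\lm(\G)$ acting as $\g_a^{-1}$. One has $D(T)^{\psi=1}\subset D^\dagger(T)$. Extending scalars to $\cH$ replaces $D$ by $D_\rig$. See \cite{CC} and \cite[\S4.4]{KPX}.

\medskip
\noindent(B) If $W$ is Artin, $x\in H^1_\Iw(W)$ and $i\geq0$, then the image of $x$ in $H^1(\mQ_p,W(-i))$ has dual exponential $\ev_{p^i}(\partial^ix)/i!$ \cite[IV.2.1]{CC}.

Now let $V$ be de Rham with weights in $[0,k]$, $k\geq1$, where $\kappa$ has weight $1$. Let $N\supset D_\rig(V)$ be Berger's differential equation \cite{Be}, and define $\ev_1:N^{\psi=1}\to D_\dR(V)$ as above. Let $\pr$ be the projection from $D_\rig(V)^{\psi=1}$ to $H^1(\mQ_p,V)$, and put $\nabla_k=\prod_{l=0}^{k-1}(\nabla-l)$. Then $\exp^*\circ\pr=\ev_1$, and $\pr(\nabla_kx)=C_k\exp(\ev_1x)$ for $x\in N^{\psi=1}$, with a nonzero constant $C_k$ independent of $V$ \cite[Theorem 3.10]{N1}.

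\medskip
\noindent(C) Let $M$ be a $(\vp,\G)$-module of rank $n$ over the Robba ring of an affinoid algebra. Then $M/(\psi-1)$ is finite over that algebra. If it vanishes for $M$ and for its Tate dual, then $M^{\psi=1}$ is finite projective of rank $n$ over $\cH$, its formation commutes with base change, and $1-\vp$ induces an isomorphism $\cR(\G)\otimes_\cH M^{\psi=1}\cong M^{\psi=0}$. See \cite[\S\S3.1, 3.3, 4.3, 4.4]{KPX}.

\subsection{Some facts on $K_1$ and localisation}

For a finite group $\Delta$, write $\mathrm{Det}(z)$ for the collection of determinants $\det\rho(z)$, where $\rho$ runs over the representations of $\Delta$. The fixed point theorem of \cite{CPT}, applied to the ring $B$ with its Frobenius lift $\vp$, reads as follows.

\medskip
\noindent(D) $\mathrm{Det}(B[\Delta]^\times)^{\Gal(B/A)}=\mathrm{Det}(A[\Delta]^\times)$.

\medskip
\noindent These rings are semilocal, so invertible matrices give the same determinants as units.

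\begin{lemma}\label{birkhoff}
Let $z\in K_1(A(\G)[\Delta])$. If every $\det\rho(z)$ is a unit of $\cO\otimes\lm(\G)$, then $\mathrm{Det}(z)=\mathrm{Det}(z_+)$ for a unit $z_+$ of $\lm(\Delta\times\G)$.
\end{lemma}
\pf Put $R=\mZ_p[\Delta\times\mu_{p-1}]$, with radical $J$. Then $\lm(\Delta\times\G)=R[[X]]$, and $R'=A(\G)[\Delta]$ is the $p$-adic completion of $R((X))$. The ring $R'/J$ is a product of matrix rings over fields $\mF_q((X))$. So $K_1(R')$ is generated by $R[[X]]^\times$, by $1+JR'$, and by the elements $Xe+1-e$ with $e\in R$ idempotent. By successive approximation modulo powers of $J$, an element of $1+JR'$ is the product of a unit of $R[[X]]$ and an element of $1+X^{-1}J\langle X^{-1}\rangle$.

Hence there is $z_+\in R[[X]]^\times$ such that, at each irreducible representation of $\Delta\times\mu_{p-1}$, the determinant of $z/z_+$ is $X^lh$, with $h$ a unit of $\cO\langle X^{-1}\rangle$ of constant term $1$. It is also a unit of $\cO[[X]]$. Reducing modulo the maximal ideal of $\cO$ gives $l=0$, and then $h=1$. \qed

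\begin{lemma}\label{frames}
Let $K/\mQ_p$ be finite. Let $G_K\to G\to\G$ be a factorisation of $\kappa$ through a compact $p$-adic Lie group. Then $R\G(K,\lm(G))\otimes\lm(G)_S$ is a free module of rank $[K:\mQ_p]$ placed in degree $1$. In particular local frames exist.
\end{lemma}
\pf The ring $\lm(G)_S$ is semilocal, and its simple modules come from a one dimensional quotient of $G$ \cite[\S4]{CFKSV}. So each simple module $k$ is a finite dimensional space over the fraction field of $\mF_p[[\G_m]]$, for some $m$, on which an open subgroup of $G_K$ acts by the tautological character. Therefore $H^0(K,k)=H^2(K,k)=0$, and $\dim H^1(K,k)=[K:\mQ_p]\dim k$ by the Euler characteristic formula. A perfect complex over a semilocal ring with these fibres has the stated form. Clearing denominators in a basis gives a frame. \qed

\section{The Coleman Map near the Boundary}

Fix $L$ large enough to trivialise the Artin representations under discussion and to contain their periods. Write $B^\dagger=A^\dagger[y]$, where $y$ is a root of a monic polynomial $P$ over $\mZ_p[[\pi]]$ which is separable modulo $p$. Extend $v_r$ to $\cR_B$ as the minimum over the coordinates in the basis of powers of $y$. This is submultiplicative.

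Put $D_k=\binom{\partial}{k}$. For $m\geq1$ put $\ell(x)=p^{-m}\log(1+p^mx)$, and define $g_k\in\mZ_p[[\pi]]$ by the Mahler expansion
\[
(1+\pi)^{\ell(x)-x}=\sum_{k\geq0}g_k\binom xk\qquad(x\in\mZ_p).
\]

\begin{lemma}\label{estimates}
There are $C,r_0>0$ such that the following hold for all $r\leq r_0$ and all large $m$.

(i) $v_r(D_kf)\geq v_r(f)-Ckr$.

(ii) $g_0=1$, and $v_r(g_k)\geq\max(2Ckr,\,v_r(\vp^m\pi))$ for $k\geq1$.

(iii) $\G_m\subset\kappa(G_L)$, and $\g_a=\sum_k((1+\pi)^{a-1}-1)^kD_k$ on $\cR_B$ for $a\in\G_m$.
\end{lemma}
\pf The map $f\mapsto\sum h^kD_kf$ is the Taylor expansion at $\pi+(1+\pi)h$. Let $\Delta_P$ be the discriminant of $P$. Hensel's lemma shows that $D_k$ maps $\mZ_p[[\pi]][y]$ into $\Delta_P^{-2k}\mZ_p[[\pi]][y]$. As $\Delta_P\neq0$ modulo $p$, the ratio $v_r(\Delta_P)/r$ is constant for small $r$. On $\cR$ the operator $D_k$ lowers $v_r$ by at most $kr$. Leibniz's rule gives (i). Shrink $r_0$ so that $4p^2Cr_0\leq1$.

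We have $\ell(x)-x=p^mh(x)$ with $h\in\mZ_p\langle x\rangle$. So $g_k$ is the $k$th Mahler coefficient of $(1+z)^{h(x)}$, where $z=\vp^m\pi$, and $g_k\in z\mZ_p[[z]]$ for $k\geq1$. Specialise $z$ to the maximal ideal of $\cO_{\mC_p}$, put $w=\min(v(z),1)$, and let $a\geq0$ be least with $p^aw\geq1$. We claim that $v(g_k)\geq kw/2p^2$.

On each coset of $p^a\mZ_p$ the function $(1+z)^{h(x)}$ is analytic of norm $1$. Amice's theorem \cite{Am} gives $v(g_k)\geq v(\lfloor k/p^a\rfloor!)\geq\lfloor k/p^{a+1}\rfloor$, which proves the claim for $k\geq p^{a+1}$. Modulo $(p,z^{p^b})$ the function has period $p^b$, so $g_k\in(p,z^{p^b})$ for $k\geq p^b$. Thus $v(g_k)\geq\min(1,kw/p)$, which proves the claim for $k<p^{a+1}$. Since $v_r(\vp^m\pi)\geq\min(1,p^mr)$, we get (ii) once $p^m\geq4p^2C$.

The two sides of (iii) are ring homomorphisms which agree on $\cR$. Both send $y$ to a root of $\g_aP$, and modulo $p$ both roots tend to $y$ as $a\to1$. The roots modulo $p$ stay a bounded distance apart, so the two coincide for $m$ large. \qed

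\medskip
It follows that
\[
\fM=\sum_kg_kD_k
\]
converges, and that $\fM-1$ raises $v_r$ by at least $\frac12v_r(\vp^m\pi)$. Hence $\fM$ is an additive automorphism of $B^\dagger$ and of $\cR_B$, and for fixed $r$ it tends to $1$ as $m\to\infty$. It commutes with $\Gal(B/A)$ and sends $(1+\pi)^x$ to $(1+\pi)^{\ell(x)}$.

Let $\chi$ be a character of $\G$ of large conductor $p^\nu$. Write $\chi(a)=\zeta_\nu^{-c\log a}$ on $\G_1$, with $c\in\mZ_p^\times$. Choose $g$ in the inertia group with $\kappa(g)=c$, and put $\iota'=g\circ\iota_{\nu-m}$. On $\G_{\nu-m}$ we have $\chi(b)=\zeta_\nu^{-c(b-1)}$. Therefore
\begin{equation}\label{phase}
\sum_{a\in a_0\G_{\nu-m}/\G_\nu}\chi(a)\zeta_\nu^{ca}=0\qquad\text{unless }a_0\in\G_m .
\end{equation}
In particular $\tau=\sum_{a\in\G_m/\G_\nu}\chi(a)\zeta_\nu^{ca}$ is the full Gauss sum, namely $\chi(c)^{-1}p^\nu/\ve(\chi)$.

For $b\in\G_m$ put $G_b=(1+\pi)^{(b-1)/p^m}\g_b$, so that $\g_b((1+\pi)\vp^mf)=(1+\pi)\vp^m(G_bf)$. Let $\Theta$ be the ring homomorphism $\exp(p^m\partial)=\sum_k(e^{p^m}-1)^kD_k$.

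\begin{lemma}\label{M}
For $f\in\cR_B$ and $\nu$ large,
\begin{equation}\label{scalar}
\sum_{a\in\G_m/\G_\nu}\chi(a)\zeta_\nu^{ca}\,\iota'(\g_af)=\tau\,\iota'(\fM f).
\end{equation}
Moreover $\fM G_b=(1+\pi)^{p^{-m}\log b}\,\fM$ and $\fM(1+p^m\partial)=\Theta\fM$.
\end{lemma}
\pf By lemma \ref{estimates}(iii), the left side of (\ref{scalar}) is $\sum_kc_k\iota'(D_kf)$, where $c_k$ is the $k$th Mahler coefficient of
\[
x\longmapsto\sum_a\chi(a)\zeta_\nu^{ca}\zeta_{\nu-m}^{c(a-1)x}=\tau\,\chi(1+p^mx)^{-1}\zeta_{\nu-m}^{-cx}=\tau\,\zeta_{\nu-m}^{c(\ell(x)-x)} .
\]
So $c_k=\tau\iota'(g_k)$, which proves (\ref{scalar}).

Replacing $f$ by $G_bf$ multiplies the left side by $\chi(b)^{-1}=\iota'((1+\pi)^{p^{-m}\log b})$. A nonzero element of the field $B^\dagger[1/p]$ is not killed by $\iota'$ for $\nu$ large. This gives the second identity on $B^\dagger$, and then on $\cR_B$ by density.

The product $D_kD_l$ is an integral combination of the $D_n$ with $\max(k,l)\leq n\leq k+l$. So both sides of the third identity are convergent series $\sum a_kD_k$ with $a_k\in\mZ_p[[\pi]]$. Such a series is determined by its values on the $(1+\pi)^x$, and both sides send $(1+\pi)^x$ to $(1+p^mx)(1+\pi)^{\ell(x)}$. \qed

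\medskip
Identify $\lm(\G_m)$ with $\mZ_p[[\pi]]$ by $[a]\mapsto(1+\pi)^{-p^{-m}\log a}$. Then $\cR(\G)=\lm(\G)\otimes_{\lm(\G_m)}\cR$, and similarly for $A(\G)$. Let $W$ be Artin of dimension $n$, and put $N=N(W)$. Define
\[
\Col:N^{\psi=0}\to\lm(\G)\otimes_{\lm(\G_m)}N,\qquad\sum_{b\in\G/\G_m}\g_b^{-1}\bigl((1+\pi)\vp^mf_b\bigr)\longmapsto\sum_b[b]\otimes\fM f_b .
\]
By lemma \ref{M} this is a well defined continuous $\G$-equivariant bijection, hence $\cR(\G)$-linear. It is also bijective on the modules $D^\dagger$ of a lattice. For $y=(y_1,\dots,y_n)$ in $N^{\psi=0}$, define $\Phi(y)\in\cR(\G)$ by
\[
\Col(y_1)\wedge\dots\wedge\Col(y_n)=\Phi(y)\,\vp^{-m}(\oo_W).
\]
For $x_1,\dots,x_n\in N^{\psi=s}$ we write $\Phi(x)$ for $\Phi((1-\vp\psi)x)$. Let $\Tw$ be the automorphism $[a]\mapsto a^{-1}[a]$ of $\cR(\G)$.

\begin{proposition}\label{boundary}
We have $\Phi(\partial y)=\Tw\,\Phi(y)$. For all $\chi$ of sufficiently large conductor $p^\nu$,
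\[
\det\Bigl(p^{-\nu}\sum_{a\in\G/\G_\nu}\chi(a)\iota_\nu(\g_ay_l)\Bigr)_l=\Phi(y)(\chi)\,\frac{\Omega(W)}{\ve(W\chi)} .
\]
\end{proposition}
\pf The first assertion follows from lemma \ref{M} and the identities $\partial\g_b=b\g_b\partial$ and $\partial((1+\pi)\vp^mf)=(1+\pi)\vp^m((1+p^m\partial)f)$. Indeed $\Theta$ induces $\Tw$ on $\lm(\G_m)$ and fixes $\oo_W$.

For the second, take $y_l=(1+\pi)\vp^mf$ and substitute $ca$ for $a$. By equivariance of $\iota_\nu$, the sum becomes $\chi(c)\,(g|W)\sum_a\chi(a)\zeta_\nu^{ca}\iota'(\g_af)$. The element $\iota'(\g_af)$ depends only on $a$ modulo $\G_{\nu-m}$, by lemma \ref{estimates}(iii). So (\ref{phase}) and (\ref{scalar}) give
\[
p^{-\nu}\sum_a\chi(a)\iota_\nu(\g_ay_l)=\ve(\chi)^{-1}(g|W)\,(\chi\otimes\iota')(\Col\,y_l).
\]
By $\G$-equivariance this holds for every $y_l$. The determinant is therefore $\ve(\chi)^{-n}\det(g\tilde\vp^\nu|W)\,\Omega(W)\Phi(y)(\chi)$. Deligne's formula for very ramified twists \cite[4.16]{De} says that $\ve(W\chi)=\ve(\chi)^n\det(g\tilde\vp^\nu|W)^{-1}$. \qed

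\medskip
A bounded element of $\cR(\G)$ is determined by its values at these $\chi$. So $\Phi$ does not depend on $m$ or $L$, and it is compatible with twisting $W$ by a finite order character of $\G$.

\section{Continuation of the Determinant}

\subsection{A Liouville argument}

\begin{proposition}\label{liouville}
Let $W$ be absolutely irreducible of dimension $n\geq2$. Then $\Phi$ is an isomorphism from $\det_\cH N(W)^{\psi=s}$ onto $\cH$. This holds for every $s\in\bar\mQ_p^\times$, and also when $s$ is the coordinate on a closed annulus in $\mathbb G_m$.
\end{proposition}
\pf The module $N=N(W)$ is absolutely irreducible by \cite{Be}. If $N/(\psi-s)$ were nonzero, some twist of $N$ would have nonzero $H^2$, and by duality $N$ would map nontrivially to a module of rank one. The same argument applies to the dual. So (C) applies to the unramified twist of $N$ over a closed annulus, and $\cL=\Phi(\det N^{\psi=s})$ is an invertible $\cH$-submodule of $\cR(\G)$ which generates $\cR(\G)$. Its fibre $\cL_s$ at a point is generated by a unit $f_s$ of $\cR(\G)$.

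Work on one component of weight space, with coordinate $X$ such that $1+X$ generates $\G_1$. For an integer $b\geq0$ put
\[
\theta_b(s)=\mathrm{Res}\bigl((1+X)^b\,df_s/f_s\bigr),
\]
where $d$ is differentiation in $X$. This does not depend on the choice of $f_s$. It is analytic in $s$. To see this, choose $l_i\in\cL$ and $l_i^*\in\cL^{-1}$ with $\sum l_il_i^*=1$. The fibre of $\sum l_i^*dl_i$ at $s$ is congruent to $df_s/f_s$ modulo $\cH\,dX$. Hence $\theta_b=\sum_{l\in\mZ}a_ls^l$ on all of $\mathbb G_m$.

Next, $\partial$ is bijective on $N$. Indeed $\cR_B$ is a Robba ring over an unramified field $L_0$, and the kernel and cokernel of $\partial$ on it are $L_0$ and $L_0\cdot(1+\pi)/\pi$. The inertia subgroup of $\ker\kappa$ acts trivially on both. It is the closed commutator subgroup of $G_{\mQ_p}$, so it has no invariants in $W$.

As $\psi\partial=p\partial\psi$, we get $\partial N^{\psi=s}=N^{\psi=ps}$. Thus $\cL_{ps}=\Tw\,\cL_s$ by proposition \ref{boundary}. The automorphism $\Tw^{p-1}$ preserves our component, and multiplies $1+X$ by some $\lambda\neq1$ in $1+p\mZ_p$. Invariance of the residue gives
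\[
\theta_b(p^{p-1}s)=\lambda^{-b}\theta_b(s),\qquad\text{that is,}\qquad a_l\,(p^{(p-1)l}-\lambda^{-b})=0 .
\]
So $\theta_b=0$ for $b\geq1$. Letting $b\to0$ in $\mZ_p$ gives $\theta_0=0$. Hence $df_s/f_s$ has no polar part.

A unit of the Robba ring factors as $cX^lf_+f_-$, where $f_\pm$ are units which are power series in $X^{\pm1}$ with constant term $1$. The polar part of its logarithmic derivative is $l\,dX/X+df_-/f_-$. Thus $f_s\in\cH^\times$. It follows that the elements of $\cL$ and of $\cL^{-1}$ have no polar part at any point $s$, and so $\cL=\cH$. \qed

\medskip
Characters are covered by Coleman's classical computation. Call $s$ \emph{generic} if no power $s^l$ with $l\geq1$ lies in $p^\mZ$. For any Artin representation put
\[
e_0(W,s)=\frac{1}{s^{a(W)}\ve(W)}\cdot\frac{\det(1-(ps)^{-1}\Fr^{-1}|W^{I_p})}{\det(1-s\Fr|W^{I_p})}.
\]

\begin{lemma}\label{rankone}
Let $\dim W=1$. Then $\Phi$ identifies $\det^{-1}R\G_\Iw(W)$ with $\lm_E$, and identifies $N(W)^{\psi=s}$ with $\cH$ for generic $s$. For $x\in(\cR^+\oo_W)^{\psi=s}$ we have $\ev_s(x)=\Phi(x)(1)\,\Omega(W)\,e_0(W,s)$, provided that $e_0(W,s)$ is finite.
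\end{lemma}
\pf Write $W=\alpha\eta$, with $\eta$ a character of $\G$ and $\alpha$ unramified, and write $\alpha$ also for $\alpha(\tilde\vp)$. Then $\vp\oo=\alpha^{-1}\oo$. Put $D^+=\cO[[\pi]]\oo$. The module $(D^+)^{\psi=0}$ is free over $\cO\otimes\lm(\G)$ on $(1+\pi)\oo$, and $\Phi((1+\pi)\oo)=1$.

The map $1-\vp\psi$ from $[D^+\xrightarrow{\psi-1}D^+]$ onto this module has kernel quasi-isomorphic to $[\cO\xrightarrow{1-\alpha^{-1}}\cO]$. The complex $[D/D^+\xrightarrow{\psi-1}D/D^+]$ is quasi-isomorphic to $[\cO\pi^{-1}\xrightarrow{\alpha-1}\cO\pi^{-1}]$. Both have trivial characteristic ideal, which proves the first assertion. Over $\cR$ the corresponding two complexes are acyclic for generic $s$, because the relevant eigenvalues of $\vp$ and $\psi$, on $t^l\oo$ and $\partial^l(\pi^{-1})\oo$, lie in $\alpha^{\mp1}p^\mZ$.

Finally $x=\Phi(x)(1+\pi)\oo+s\vp x$. We may compute $\ev_s$ with $\nu=\max(1,a(W))$, and $\iota_\nu(\oo)=\alpha^\nu\Omega(W)$. If $\eta\neq1$, the term $\vp x$ contributes nothing, and we get $\Phi(x)(1)\Omega(W)(ps)^{-\nu}\alpha^\nu\sum_a\eta(a)\zeta_\nu^a$. If $\eta=1$, then $\ev_s(x)=(1-\alpha/ps)\iota_0(x)$ and $(1-s/\alpha)\iota_0(x)=\Phi(x)(1)\Omega(W)$. \qed

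\medskip
All these constructions are multiplicative in direct sums. So for every Artin representation $W$ the condition $\Phi=1$ defines a basis $\bb(W)$ of $\det^{-1}R\G_\Iw(W)$ over $\lm_E$. It also defines a basis $\bb(W,s)$ of $\det N(W)^{\psi=s}$, for generic $s$, and for all $s$ if $W$ has no constituent of dimension one. Put
\[
e(W,s)=\det\ev_s(\bb(W,s))/\Omega(W),\qquad\fd(W,s)=e(W,s)/e_0(W,s).
\]
The defect $\fd$ is multiplicative in $W$ and is $1$ on characters.

\begin{proposition}\label{defect}
We have $\fd(W,s)=cs^l$ for some $c\neq0$ and $l\in\mZ$. For an unramified character $\alpha$ of finite order, $\fd(W\alpha,s)=\fd(W,s/\alpha)$. For all sufficiently ramified characters $\chi$ of $\G$, the function $\fd(W\chi,s)$ is identically $1$.
\end{proposition}
\pf We may take $W$ as in proposition \ref{liouville}. Since $tN/(\psi-s)=0$, the map from $N^{\psi=s}$ to $(N/tN)^{\psi=s}$ is onto. Hence $\ev_s$ is onto $D_\dR(W)$. So $e(W,s)$ is analytic and nowhere zero on $\mathbb G_m$, and is therefore a monomial.

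The second assertion follows from $N(W\alpha)=N(W)\oo_\alpha$ and $\ve(W\alpha)=\alpha^{-a(W)}\ve(W)$.

For the third, $\bb(W\chi,s)=\bb(W,s)$. If $\chi$ has conductor $p^\nu$, the sum $\sum_a\chi(a)\iota_\nu(\g_a\,\cdot\,)$ kills $\vp(x)$. Also $a(W\chi)=n\nu$. So proposition \ref{boundary} gives $\fd(W\chi,s)=1$ at $s=1$ and at $s=p$, once $\nu$ is large. A monomial with these two values is $1$. \qed

\subsection{Congruences}

Let $\Delta$ be a finite group. Let $T$ be a free right $\mZ_p[\Delta]$-module of finite rank on which $G_{\mQ_p}$ acts through a finite quotient. Let $u:T\to H^1_\Iw(T)$ induce a local frame of $T\otimes\lm(\G)$, and choose $f\in K_1(\lm(\Delta\times\G)_S)$ whose boundary is minus the class of its cone. For a representation $\rho$ of $\Delta$, let $u_\rho$ be the image under $u$ of a basis of $T\otimes_\Delta\rho$ with exterior product $w$.

\begin{proposition}\label{congruences}
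There is $z\in\lm(\Delta\times\G)^\times$ with $\Phi(u_\rho)=\det\rho(fz)$ for all $\rho$.
\end{proposition}
\pf The $A[\Delta]$-module $D=D(T)$ becomes free over $B[\Delta]$, so it is free. Choose an isomorphism $U:A\otimes T\to D$, and view it as an automorphism of $B\otimes T$. An element $h\in\ker\kappa$ multiplies both $\det\rho(U)$ and $\sigma^{-m}\Omega(T\otimes\rho)$ by $\det(h|T\otimes\rho)^{-1}$. Both are determinants of invertible matrices over $B[\Delta]$. By (D) their ratio lies in $\mathrm{Det}(A[\Delta]^\times)$.

Now let $Y=U^{-1}\circ\Col\circ(1-\vp)\circ u$, an endomorphism of $A(\G)\otimes T$. Modulo $p$, the map $u$ is injective on $\lm(\G)\otimes T$, the map $1-\vp$ has finite kernel, and $\Col$ is bijective. So $Y$ is injective modulo $p$. As $A(\G)/p$ is a product of fields, $Y$ is invertible.

Thus $\rho\mapsto\Phi(u_\rho)/\det\rho(f)$ is the determinant of an element of $K_1(A(\G)[\Delta])$. Its values lie in $\lm_E^\times$, because $\bb(T\otimes\rho)$ is a basis. Being units of $\cO\otimes A(\G)$ as well, they are units of $\cO\otimes\lm(\G)$. Apply lemma \ref{birkhoff}. \qed

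\medskip
For abelian $\Delta$ this says that the $\bb(T\otimes\rho)$ are the specialisations of a unique basis $\bb(T)$ of $\det^{-1}R\G_\Iw(T)$.

\section{Characters of Arbitrary Conductor}

This section proves the following.

\begin{theorem}\label{nodefect}
$\fd(W,s)=1$ for every Artin representation $W$ of $G_{\mQ_p}$.
\end{theorem}

\subsection{An approximation to $\Phi$}

We need a description of $\Phi$ which makes sense beyond Artin representations. Let $R$ be a finite flat commutative $\mZ_p$-algebra. Let $M$ be a $(\vp,\G)$-module over $R\otimes\cR$ with a basis $e=(e_l)$, and let $\oo$ be a basis of $\det M$ which is an eigenvector of $\vp$. Fix a small rational $r>0$ such that $t$ has no zero on the circle $v(\pi)=r$, and restrict $M$ to this circle. The symbol $o(1)$ refers to the norm on the circle as $m\to\infty$.

Put $G=G_{\exp(p^m)}$. As $\g_a\to1$ in operator norm when $a\to1$, we have $G-1=\pi(1+o(1))$. Multiplication by $\pi$ shifts $v_r$ by exactly $r$, so $(G-1)^k=\pi^k(1+o(1))$ uniformly in $k\in\mZ$. Therefore the map
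\[
I:\sum f_l(\pi)e_l\longmapsto\sum f_l(G-1)e_l
\]
is $1+o(1)$, and $I^{-1}G=(1+\pi)I^{-1}$. Using $I^{-1}$ in place of $\fM$ in the definition of $\Phi$, we obtain an $\cH$-multilinear form $\Phi_{m,e}$ on $M^{\psi=0}$. Its values are functions on the circles $v(X)=r/p^{m-1}$ in weight space.

\begin{lemma}\label{approx}
(i) Changing $e$ to another basis on the circle multiplies $\Phi_{m,e}$ by $1+o(1)$. If $M$ comes from an Artin representation, then $\Phi_{m,e}=(1+o(1))\Phi$.

(ii) Let $e$ be a basis of $D^\dagger(T)$, where $T$ is a representation free over $R$, and let $\oo=\oo_T$. Then $\Phi_{m,e}$ takes values in $R\otimes A(\G)$ on $D^\dagger(T)^{\psi=0}$. Its base change to a finite $R$-algebra of finite cardinality depends only on the base changes of $T$ and $e$.

(iii) A sequence of elements of $R\otimes A(\G)$ which converge on these circles, and are $o(1)$ there, tends to $0$ in the weak topology.
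\end{lemma}
\pf Let $J$ and $J'$ be two operators of the form $1+o(1)$ which intertwine $G$ with $1+\pi$. Then $J'J^{-1}$ commutes with $\pi$. So it is a matrix of the form $1+o(1)$, and its determinant is the ratio of the two forms. As $\fM$ is such an operator, (i) follows.

In (ii) the operators $(G-1)^{\pm1}$ and $I^{\pm1}$ preserve integral coefficients. The form $\Phi_{m,e}$ is the determinant with respect to the $R\otimes A(\G)$-basis $(1+\pi)\vp^m(e_l)$, multiplied by $\wedge e/\vp^{-m}\oo$. Both factors commute with base change.

For (iii), suppose that $v(a_k)+kr/p^{m-1}\geq c$ for all $k$. Then $\sum a_kX^k$ lies in $X^{c-l}R[[X]]$ modulo $p^l$, for integers $c\geq l$. \qed

\subsection{Lubin--Tate characters}

Let $K\neq\mQ_p$ be a finite extension of $\mQ_p$ in $\bar\mQ_p$. In the rest of this section $d$ is its degree, $f$ its residue degree, and $d_K$ the exponent of its different. Choose a generic uniformiser $\varpi$. Let $\G_K$ be the Galois group of the Lubin--Tate tower for $\varpi$, and let $\vartheta:\G_K\cong\cO_K^\times$ be its character. Fix coset representatives $s_1=1,s_2,\dots,s_d$ of $G_{\mQ_p}/G_K$. They give a basis of every induced character.

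By proposition \ref{congruences} and passage to the limit, $\det^{-1}R\G_\Iw(\Ind\,\lm(\G_K))$ has a basis $\bb$ which specialises to $\bb(\Ind\,\chi)$ at each $\chi$ of finite order. We compute its specialisation at
\[
\delta=\chi\vartheta^k,\qquad k\geq1,\quad\chi\text{ a nontrivial character of $\G_K$ of finite order}.
\]
Below, $C_k$ denotes an element of $\mC_p^\times$, possibly different at each occurrence, which is \emph{independent of $\chi$}.

The character $\vartheta$ is crystalline with $\vp^f=\varpi^{-1}$. For $E$ large, its crystalline module has a generator $\beta$ with $\vp\beta=\lambda\beta$, where $\lambda\in E$ and $\lambda^f=\varpi^{-1}$. Put $V=\Ind\,\delta$ and $W=\Ind\,\chi$. Then $V$ has weights $(k,0,\dots,0)$, and $D_\dR(V)=D_\dR(W)\beta^k$. As $\chi$ is ramified, the sequence
\[
0\to D_\dR(V)/\Fil^0\xrightarrow{\exp}H^1(K,\delta)\xrightarrow{\exp^*}\Fil^0\to0
\]
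is exact. It identifies $\det H^1(K,\delta)$ with $\det D_\dR(W)$. Composing with $D_\dR(W)\to\bar\mQ_p\otimes_EW=\bar\mQ_p^{\,d}$, we get a map $\det_\dR:\det H^1(K,\delta)\to\bar\mQ_p$. Let $\bb_\delta\in\det H^1(K,\delta)$ be the specialisation of $\bb$ at $\delta$ and at the trivial character of $\G$.

\begin{proposition}\label{derham}
$\det_\dR(\bb_\delta)=C_k\,\Omega(V)\,e(W,\lambda^k)$.
\end{proposition}
\pf Let $D=D_\rig(V)$. Its differential equation is $N'=N(W)\beta^k$, so $N'^{\,\psi=1}=N(W)^{\psi=\lambda^k}\beta^k$. Note that $\lambda^k$ is generic. We have $\det D=t^k\det N'$.

The quotient $N'/D$ is supported at the zeros of $t$. Its stalk at level $\nu$ is $\mQ_p(\zeta_\nu)[t]/t^k\otimes D_\dR(V)/\Fil^0$, and $\psi$ acts by the normalised trace. Thus $(N'/D)^{\psi=1}\cong\cH/(\nabla_k)$. The weights of $\delta$ are not all equal, so $\delta$ is nontrivial on $G_{K(\mu_{p^\infty})}$, and $D/(\psi-1)=0$. Hence
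\begin{equation}\label{modification}
N'^{\,\psi=1}/D^{\psi=1}\cong\cH/(\nabla_k).
\end{equation}

Identify $\det N'$ with $\det N(W)$ by means of $\beta^k$, and write $t^{-k}\oo_V=c\,\oo_W$ with $c\in E$. The periods of $\beta$ do not depend on $\chi$, so $c=C_k\Omega(V)/\Omega(W)$. By (\ref{modification}),
\[
\bb'=c\,\nabla_k\,\bb(W,\lambda^k)
\]
is a basis of $\det D^{\psi=1}$. We claim that it is the specialisation of $\bb$ at $\delta$.

The modules $D$ and $N'$ coincide on our circle. In the variable $\pi$ on weight space, $\nabla$ is $t/p^m$. Also $\vp^{-m}(t^k)=(t/p^m)^k$. So lemma \ref{approx}(i) gives, for any basis $e'$ of $D$,
\begin{equation}\label{normalised}
\Phi_{m,e'}(\bb')=(1+o(1))\prod_{l=0}^{k-1}\frac{t/p^m-l}{t/p^m}=1+o(1).
\end{equation}

By lemma \ref{frames}, choose $x=(x_1,\dots,x_d)$ in $H^1_\Iw(\Ind\,\lm(\G_K))$ which is a basis after localisation at $S$. Write $\wedge x=\xi\bb$ with $\xi\in\lm(\G_K\times\G)_S^\times$. Since $\cH^\times=\lm_E^\times$, we also have $\wedge x(\delta)=(h_1/h_2)\bb'$ for nonzero divisors $h_1,h_2\in\cO\otimes\lm(\G)$. We must show that $h_1=h_2\xi(\delta)$ in $\cO\otimes A(\G)$.

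Fix $l\geq1$, and a finite quotient $\Delta$ of $\G_K$ through which $\delta$ factors modulo $p^l$. Choose a basis $e$ of $D^\dagger(\Ind\,\mZ_p[\Delta])$. Specialise it by $\delta:\mZ_p[\Delta]\to\cO/p^l$, and lift the result to a basis $e'$ of $D^\dagger(\Ind\,\cO(\delta))$. By lemma \ref{approx}(ii),
\[
\Phi_{m,e'}(x(\delta))\equiv\delta\bigl(\Phi_{m,e}(x_\Delta)\bigr)\pmod{p^l}.
\]
By (i) and (iii) of that lemma, $\Phi_{m,e}(x_\Delta)$ tends weakly to $\Phi(x_\Delta)$, which is the image of $\xi$. By (\ref{normalised}) and (iii), $h_2\Phi_{m,e'}(x(\delta))$ tends weakly to $h_1$. So $h_1\equiv h_2\xi(\delta)$ modulo $p^l$ for every $l$. This proves the claim.

Finally, write $\bb(W,\lambda^k)=y_1\wedge\dots\wedge y_d$ with $y_l\in N'^{\,\psi=1}$ and $\ev_1(y_l)\in\Fil^0$ for $l\geq2$. After localising at the trivial character of $\G$, the quotient (\ref{modification}) is $D_\dR(V)/\Fil^0$ via $\ev_1$. So $y_2,\dots,y_d$ lie in the localisation of $D^{\psi=1}$. By (B),
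\[
\bb_\delta=c\,C_k\exp(\ev_1y_1)\wedge\pr\,y_2\wedge\dots\wedge\pr\,y_d,\qquad\exp^*(\pr\,y_l)=\ev_1y_l .
\]
Thus $\det_\dR(\bb_\delta)=c\,C_k\,\Omega(W)e(W,\lambda^k)$. \qed

\subsection{The character variety}

Let $\fX$ be the smooth rigid curve over $\mC_p$ of locally $K$-analytic characters of $\cO_K^\times$. Let $(\omega_\nu)$ generate the Tate module of the Lubin--Tate group, and let $\partial_K$ be its invariant derivation. Schneider and Teitelbaum \cite{ST} parametrise the locally $K$-analytic characters $\kappa_z$ of $\cO_K$ by the points $z$ of the open unit disc, with $\kappa_z(ab)=\kappa_{[a]z}(b)$. They show that the Fourier transform identifies locally $K$-analytic distributions on $\cO_K$ with functions on the disc. Multiplication by the variable corresponds to a nonzero multiple of $\partial_K$.

The characters trivial on the roots of unity $\mu(K)$ form the identity component $\fX^0$. Indeed the logarithm embeds $\cO_K^\times/\mu(K)$ in a fractional ideal, so these characters are the image of a disc.

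Away from the trivial character, $H^0(K,\delta)=H^2(K,\delta)=0$ on $\fX$. So the spaces $H^1(K,\delta)$ form a vector bundle of rank $d$ there, whose determinant is trivialised by $\bb$. It has two further structures.

\emph{A section.} Let $\mathcal U$ be the group of norm compatible principal units in the Lubin--Tate tower. Class field theory gives $H^1(K,\delta)=\mathrm{Hom}_{\G_K}(\mathcal U,\delta)$. For $\mathbf u\in\mathcal U$, let $g_{\mathbf u}$ be its Coleman power series \cite{Cn}, and let $\mu_{\mathbf u}$ be the distribution with Fourier transform $\log g_{\mathbf u}$. Then
\[
c_\delta:\mathbf u\longmapsto\int_{\cO_K^\times}\delta\,d\mu_{\mathbf u}
\]
is an analytic section of the bundle.

\emph{A quotient.} The Sen operator of $\Ind\,\delta$ is diagonal in the basis $s_l$, and kills $s_2,\dots,s_d$. A class $c\in H^1(K,\delta)$ gives an extension of the trivial representation by $\Ind\,\delta$. Apply the Sen operator of this extension to a lift of $1$, and let $\theta(c)\in\mC_p^{d-1}$ be the last $d-1$ coordinates. The Sen operator varies analytically in families \cite{Sen,BC}, so $\theta$ is a map of vector bundles. At $\delta=\chi\vartheta^k$, the vector $\theta(c)$ is the image of $\exp^*(c)$ modulo $t$, by Kato's description of $\exp^*$ as division by $\log\kappa$ \cite[II.1.2, II.1.4]{Kato}. Its coordinates therefore differ from those used in $\det_\dR$ only by periods of $\beta^k$.

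\begin{proposition}\label{Xi}
There is a meromorphic function $\Xi$ on $\fX-\{1\}$ such that $\Xi(\chi\vartheta^k)=C_k/\fd(\Ind\,\chi,\lambda^k)$ for all nontrivial $\chi$ of finite order and all $k\geq1$.
\end{proposition}
\pf Let $\chi$ have conductor $\varpi^\nu$, let $\delta=\chi\vartheta^k$, and put $\mathfrak g(\chi)=\sum_b\chi(b)^{-1}\kappa_{\omega_\nu}(b)$, the sum being over $(\cO_K/\varpi^\nu)^\times$. Expanding $\chi$ in additive characters gives
\[
c_\delta(\mathbf u)=\frac{C_k}{\mathfrak g(\chi)}\sum_b\chi(b)^{-1}(\partial_K^k\log g_{\mathbf u})([b]\omega_\nu).
\]
Kato's explicit reciprocity law \cite[II.2.1.7]{Kato} states that the twist of $\mathbf u$ by $\vartheta^{-k}$ has, at level $\nu$, dual exponential $\pm\varpi^{-\nu k}(\partial_K^k\log g_{\mathbf u})(\omega_\nu)/(k-1)!$ with respect to a fixed basis. As $\exp$ is adjoint to $\exp^*$, it follows that $c_\delta=\exp(w_\delta)$, where $w_\delta$ has first coordinate $C_k\varpi^{\nu k}/\mathfrak g(\chi)$.

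In particular $\theta(c_\delta)=0$, and $\theta$ is onto, at these points. They accumulate in every component of $\fX$. So $\theta(c_\delta)=0$ identically, and the equation
\[
c_\delta\wedge c_2\wedge\dots\wedge c_d=\Xi_1(\delta)\,\det(\theta c_2,\dots,\theta c_d)\;\bb_\delta/\Omega(\Ind\,\delta)
\]
defines a meromorphic function $\Xi_1$, independent of the local sections $c_l$. It is holomorphic wherever $\theta$ is onto. Applying $\det_\dR$ and proposition \ref{derham}, we get
\[
\Xi_1(\chi\vartheta^k)=\frac{C_k\,\varpi^{\nu k}}{\mathfrak g(\chi)\,e(W,\lambda^k)}=\frac{C_k\,\varpi^{\nu k}\lambda^{ka(W)}\,\ve(W)}{\mathfrak g(\chi)\,\fd(W,\lambda^k)} .
\]

Now $a(W)=f(\nu+d_K)$, so $\varpi^{\nu k}\lambda^{ka(W)}=\varpi^{-kd_K}$ is independent of $\chi$. By inductivity in degree zero, $\ve(W)$ is a constant times the local constant of $\chi$ over $K$. Since $\chi(\varpi)=1$, the latter is a constant times a Gauss sum, formed with a compatible system of primitive characters of the groups $\cO_K/\varpi^\nu$. This system differs from $(\kappa_{\omega_\nu})$ by a fixed unit. Hence $\ve(W)/\mathfrak g(\chi)$ is a constant times $\chi(b_0)$, for a fixed $b_0\in\cO_K^\times$. Take $\Xi(\delta)=\Xi_1(\delta)/\delta(b_0)$. \qed

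\medskip
\noindent{\bf Proof of theorem \ref{nodefect}:} Write $\fd(\Ind\,\chi,s)=c(\chi)s^{l(\chi)}$. For nontrivial $\chi,\chi'$ of finite order, consider the meromorphic function $Q_{\chi,\chi'}(\delta)=\Xi(\chi\delta)/\Xi(\chi'\delta)$ on $\fX^0$ minus at most two points. For $k\geq1$ divisible by $|\mu(K)|$,
\[
Q_{\chi,\chi'}(\vartheta^k)=\frac{c(\chi')}{c(\chi)}\,\lambda^{k(l(\chi')-l(\chi))}.
\]
Fix such a $k$. The points $\vartheta^{k(1+p^a)}$ tend to $\vartheta^k$ as $a\to\infty$, and $\lambda$ is not a unit. So $l(\chi)=l(\chi')$. Then $Q_{\chi,\chi'}$ is constant on a set with an accumulation point, and is therefore the constant $c(\chi')/c(\chi)$.

Let $\eta=\chi_0\circ N_{K/\mQ_p}$, where $\chi_0$ is a character of $\G$ of large $p$-power order. Then $\eta\in\fX^0$, and $Q_{\chi\eta,\chi'\eta}(\delta)=Q_{\chi,\chi'}(\eta\delta)$. Hence $c(\chi')/c(\chi)=c(\chi'\eta)/c(\chi\eta)$. But $N_{K/\mQ_p}\circ\vartheta$ is an unramified twist of $\kappa$, so $\Ind(\chi\eta)$ is an unramified twist of $(\Ind\,\chi)\chi_0$. Proposition \ref{defect} gives $c(\chi\eta)=c(\chi'\eta)=1$ and $l(\chi\eta)=0$. Thus $c$ and $l$ are constant, with values $1$ and $0$.

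Every ramified finite order character of $G_K$ is an unramified twist of such a $\chi$. So $\fd(\Ind\,\chi,s)=1$ for all $K$ and all ramified $\chi$; for $K=\mQ_p$ this is lemma \ref{rankone}.

It remains to write an irreducible $W$ of dimension at least $2$ as an integral combination of such representations. In the image of $W$, the inertia group is nontrivial and solvable. It therefore contains a nontrivial abelian subgroup $Z$ which is normal in the image. By Clifford theory, $W$ is induced from a representation $W'$ of a subgroup $G'$, on which $Z$ acts by a nontrivial character $\omega$. By Brauer's theorem for $G'/Z$, the representation $W'$ is an integral combination of representations induced from subgroups $G''\supset Z$ with $G''/Z$ nilpotent, on which $Z$ acts by $\omega$. The group $G''/\ker\omega$ is nilpotent. So the irreducible constituents of these representations are induced from characters extending $\omega$, and such characters are ramified. \qed

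\section{Proof of the Main Conjecture}

We return to the notation of the introduction.

\medskip
\noindent{\bf Proof of theorem \ref{local}:} Let $W$ be Artin with $H^0(\mQ_p,W(-i))=0$, and let $x_1,\dots,x_n\in H^1_\Iw(W)$. We claim that their images in $H^1(\mQ_p,W(-i))$ satisfy
\begin{equation}\label{formula}
\det(\exp^*x_l)=i!^{-n}\,\Phi(x)(\kappa^{-i})\,\Omega(W)\,e_0(W,p^i).
\end{equation}
It suffices to treat irreducible $W$. We have $\Phi(\partial^ix)(1)=\Phi(x)(\kappa^{-i})$. So in dimension at least two, (\ref{formula}) follows from (B) and theorem \ref{nodefect}. In dimension one it follows from (B) and lemma \ref{rankone}, whose proof shows that $(D^+)^{\psi=1}$ and $D^{\psi=1}$ agree after localisation at $\kappa^{-i}$.

Choose $f\in K_1(\lm_S)$ with $\partial f=-[\cC_{p,u}]$. For a finite quotient $\Delta$ of $G$, consider the homomorphism $G\to\Delta\times\G$ whose second component is $\kappa$. The base change of $T$ along it is $\Ind\,\mZ_p[\Delta]\otimes\lm(\G)$. So proposition \ref{congruences} applies. For each Artin representation $\rho$ of $G$ it shows that
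\[
z_\rho=\Phi(u_\rho)/\det\rho(f)
\]
is a unit of $\cO\otimes\lm(\G)$. It also shows, on evaluating at the trivial character of $\G$, that the set
\[
Z_\Delta=\{z\in\lm^\times:\ z(\rho)=z_\rho(1)\text{ for all representations $\rho$ of $\Delta$}\}
\]
is nonempty. These sets are compact and decrease as $\Delta$ grows. Choose $z$ in their intersection.

As $\Phi$ is compatible with twists, $z(\rho\chi)=z_{\rho\chi}(1)=z_\rho(\chi)$ for every character $\chi$ of $\G$ of finite order. An Iwasawa function is determined by these values, so $z(\rho\kappa^{-i})=z_\rho(\kappa^{-i})$. Put $\xi_u=fz$. Then $\xi_u(\rho\kappa^{-i})=\Phi(u_\rho)(\kappa^{-i})$, and (\ref{formula}) gives the stated value. \qed

\medskip
\noindent{\bf Proof of theorem \ref{main}:} By \cite{Ka2} there is $\zeta^+\in K_1(\lm^+_S)$ with $\partial\zeta^+=[\cC^+]$ which has the values (a) for even $k$. Its restrictions to cyclotomic lines are thus the $p$-adic Artin $L$-functions, so (a) holds for all $k\geq2$ \cite{Gr}.

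For the minus part consider the triangle
\[
R\G_c(G_{F,\Sigma},\lm^-)\to\cC^-\to R\G(\mQ_p,T^-)\oplus\bigoplus_{v\in\Sigma,\ v\nmid p}R\G(F_v,\lm^-).
\]
Let $\#$ be the anti-involution $g\mapsto\kappa(g)g^{-1}$. It preserves $S$ and exchanges $\lm^+$ and $\lm^-$. By Poitou--Tate duality the first term is $R\mathrm{Hom}(\cC^+,\lm^+)^\#[-3]$. So it is $S$-torsion, and its class is $\partial((\zeta^+)^\#)$. In the situation of (b),
\[
(\zeta^+)^\#(\rho\kappa^{-i})=\zeta^+(\rho^\vee\kappa^{1+i})=L(\rho^\vee,-i)\prod_{v\in\Sigma}\det(1-q_v^i\Fr_v|\rho^{I_v}).
\]

For $v\nmid p$ we use noncommutative Euler factors, as in Witte \cite{Wi}. Let $M$ be the projective module of invariants of $\lm^-$ under the prime-to-$p$ part of $I_v$, and let $\tau$ generate the quotient $\mZ_p(1)$ of $I_v$. Then $R\G(I_v,\lm^-)=[M\xrightarrow{\tau-1}M]$. Frobenius acts on the two terms by $\Fr_v$ and by $\Fr_v'=\Fr_v(1+\tau+\dots+\tau^{q_v-1})$. As $\kappa(\Fr_v)$ has infinite order, $1-\Fr_v$ and $1-\Fr'_v$ are invertible on $M_S$. So $R\G(F_v,\lm^-)$ is $S$-torsion, with class $\partial\xi_v$ for $\xi_v=[1-\Fr_v']/[1-\Fr_v]$. Computing determinants on the cohomology of $I_v$ gives
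\[
\xi_v(\rho\kappa^{-i})=P_v/\det(1-q_v^i\Fr_v|\rho^{I_v}).
\]

The triangle now shows that $\cC^-$ and $R\G(\mQ_p,T^-)$ agree after localisation at $S$. By lemma \ref{frames}, frames exist, and every frame $u$ restricts to the minus part of a local frame. Let $\xi_u^-$ be the minus part of the element given by theorem \ref{local}, and put
\[
\zeta_u=\Bigl(\zeta^+,\ (\zeta^+)^\#\,(\xi_u^-)^{-1}\prod_{v\in\Sigma,\ v\nmid p}\xi_v\Bigr)\in K_1(\lm_S^+)\times K_1(\lm_S^-).
\]
Then $\partial\zeta_u=[\cC_u]$. Multiplying the values, and using the inductivity of Euler factors at $p$, gives (b).

Two solutions differ by the image of some $z\in K_1(\lm)$. On each cyclotomic line through an irreducible Artin representation, $\zeta_u$ is finite and nonzero at infinitely many of the interpolation points, and $z$ takes the value $1$ at these. So $z$ is $1$ on the whole line, and $z\in SK_1(\lm)$. \qed

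\begin{remark}\label{limits}
The hypothesis $\mu=0$ was used only to know that $\cC^+$ is $S$-torsion and that $\zeta^+$ exists. If $G$ has dimension one, we may replace $\lm_S$ by the total ring of fractions. A frame in this wider sense differs, at $p$, from the minus part of a local frame by an invertible matrix over that ring, so the proof is unchanged. With \cite{JN}, this form of theorem \ref{main} holds unconditionally when $G$ has an abelian Sylow $p$-subgroup.

The proof also gives (b) for $i=0$, provided that $\rho$ has no invariants under the decomposition groups at $\Sigma$ and that $\zeta^+(\rho^\vee\kappa)=L_\Sigma(\rho^\vee,0)$. The last equality holds for monomial $\rho$. We do not prove it in general.
\end{remark}

\section{Examples}

The hypothesis $\mu=0$ holds whenever $F_\infty$ is a pro-$p$ extension of an abelian number field, by the theorem of Ferrero and Washington \cite{FW}. So theorem \ref{main} is unconditional in the following cases.

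\medskip
\noindent(1) Let $F=\mQ$, $F_\infty=\mQ(\mu_{p^\infty})$ and $\Sigma=\{p\}$. At $\kappa^{-i}$, with $i$ odd, the twisted cyclotomic units have dual exponential $\pm(1-p^{-i-1})\zeta(-i)/i!$. This cancels the $L$-value in (b), and the theorem is the formulation of the classical Main Conjecture by cyclotomic units. In general the pair $(u,\zeta_u)$ takes the place of these units.

\medskip
\noindent(2) Let $p=37$ and $F=\mQ(\mu_{37})^+$. Adjoin $\mu_{37}$ to the $\mZ_{37}\rtimes\mZ_{37}$-extension of $F$ considered in \cite{Ka1}. The theorem proved there describes the torsion Iwasawa module of the totally real subfield. Theorem \ref{main} also describes the minus part, which has rank $18$.

\medskip
\noindent(3) Let $k$ be an imaginary quadratic field, and let $\alpha\in k^\times$ have norm $1$ and infinite order. All conjugates of the roots of $\alpha$ have absolute value $1$. So $k(\mu_{p^\infty},\alpha^{1/p^\infty})$ is a CM-admissible extension of $\mQ$, with nonabelian Galois group of dimension two, and the theorem applies to it for every odd $p$.

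\end{document}
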